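\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\ads}{\operatorname{AdS}}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The $K$-time problem]{Evolution of convex hypersurfaces in anti-de Sitter spacetimes and the $K$-time problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10; Secondary 53C50, 35K55}

\begin{document}

\begin{abstract}
In every dimension $n+1\ge4$, the past of the convex core of a globally hyperbolic anti-de Sitter spacetime can fail to be foliated by Cauchy hypersurfaces of constant Gau\ss--Kronecker curvature. Using a flow whose speed is an angle, we find all concave curvature functions of power type for which a foliation by convex hypersurfaces always exists.
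\end{abstract}
\maketitle

\section{Introduction}

A foliation by spacelike hypersurfaces of constant curvature gives a spacetime a preferred time. Globally hyperbolic maximal Cauchy-compact (GHMC) anti-de Sitter spacetimes have such a foliation for the mean curvature in all dimensions \cite{ABBZ}. In dimension $2+1$, Barbot, B\'eguin and Zeghib \cite{BBZ} proved that the past of the convex core also has a $K$-time, that is, a foliation by Cauchy surfaces of constant Gau\ss\ curvature. Whether this holds in arbitrary dimension is Question 6.1 in the problem list \cite{BBD}, where the same question is raised for other symmetric functions of the principal curvatures.

General existence theorems such as \cite{Gerhardt} require barriers, and here the barriers are the difficulty. We follow an idea of Smoczyk \cite{Smoczyk} and use a flow whose speed is an angle, which needs no barriers.

Let $M$ be a quasi-Fuchsian anti-de Sitter spacetime of dimension $n+1\ge3$ (see section \ref{sec 2}) and let $M^-$ be the past of its convex core. A \emph{convex hypersurface} will be a smooth spacelike Cauchy hypersurface whose principal curvatures $\lambda_1\le\dots\le\lambda_n$, taken with respect to the future unit normal $N$, are positive. A \emph{curvature function} is a smooth, positive, symmetric function $F$ on $(0,\infty)^n$, homogeneous of degree one, with $\partial F/\partial\lambda_i>0$ and $F(1,\dots,1)=1$. An \emph{$F$-time} is a time function on $M^-$ whose level sets are convex hypersurfaces with constant $F$. As in \cite{BBD}, the level sets are thus required to be Cauchy hypersurfaces. We prove two theorems.

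\begin{theorem}\label{main1}
Let $F$ be a concave curvature function such that, for some $B\ge1$,
\begin{equation}\label{bal}
B^{-1}\sqrt{\lambda_1\lambda_n}\le F(\lambda)\le B\sqrt{\lambda_1\lambda_n}\,.
\end{equation}
Let $M$ be quasi-Fuchsian and $0<\alpha<\pi/2$. Starting from any convex hypersurface of $M$, the flow
\begin{equation}\label{flow}
\frac{d}{dt}X=\phi N\,,\qquad\phi=\arctan F-\alpha\,,
\end{equation}
exists for all $t\ge0$. It converges smoothly and exponentially to the unique convex hypersurface $\Sigma_\alpha$ with $F=\tan\alpha$. These hypersurfaces exist for all $\alpha$ and form a smooth foliation of $M^-$. In particular $M^-$ has an $F$-time.
\end{theorem}

\begin{theorem}\label{main2}
For every $n\ge2$ there are quasi-Fuchsian spacetimes $M_0$ of dimension $n+1$, with holonomy arbitrarily close to a Fuchsian one, that have the following property. Let $F$ be a curvature function with
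\begin{equation}\label{power}
F(s,1,\dots,1)\asymp s^{\rho_-}\,,\qquad F(s,\dots,s,1)\asymp s^{\rho_+}\qquad(s\to0)\,.
\end{equation}
\begin{enumerate}[i)]
\item If $\rho_-<1/2$, then $\max F$ has a positive lower bound over all convex hypersurfaces of $M_0$, and $M_0^-$ has no $F$-time.
\item If $\rho_+>1/2$, let $M_1$ be $M_0$ with the opposite time orientation. Then $\min F$ has an upper bound over all convex hypersurfaces of $M_1$, and $M_1^-$ has no $F$-time.
\end{enumerate}
\end{theorem}

\begin{definition}
A curvature function is \emph{balanced} if it satisfies \eqref{bal}, and \emph{of power type} if it satisfies \eqref{power} for some $\rho_\pm$.
\end{definition}

Every algebraic curvature function is of power type. With $s=\lambda_1/\lambda_n$, monotonicity gives
$$\lambda_nF(s,\dots,s,1)\le F(\lambda)\le\lambda_nF(s,1,\dots,1)\,.$$
Hence $\rho_-\le\rho_+$, and $F$ is balanced exactly when $\rho_-=\rho_+=1/2$. For $K=\lambda_1\cdots\lambda_n$ the exponents of $K^{1/n}$ are $1/n$ and $1-1/n$. This leads to the answer to the question in \cite{BBD}.

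\begin{corollary}\label{cor}
\begin{enumerate}[i)]
\item If $n\ge3$, neither the past nor the future of the convex core of $M_0$ is foliated by smooth spacelike Cauchy hypersurfaces of constant $K$.
\item A concave curvature function $F$ of power type admits an $F$-time in every quasi-Fuchsian spacetime of dimension $n+1$ if and only if it is balanced.
\end{enumerate}
\end{corollary}

\begin{remark}
The geometric mean of the arithmetic and harmonic means,
$$F_0=\Bigl(\frac{\lambda_1+\dots+\lambda_n}{\lambda_1^{-1}+\dots+\lambda_n^{-1}}\Bigr)^{1/2},$$
is concave and balanced, and $F_0^2=K$ for $n=2$. So the theorem of \cite{BBZ} holds in all dimensions once $K$ is replaced by $F_0^2$. For $n\ge3$ no root of a polynomial can serve. Indeed, if $F^d$ is a polynomial, then by monotonicity it is divisible by $\lambda_1^{d\rho_-}$, hence by $K^{d\rho_-}$, and therefore $\rho_-\le1/n$.
\end{remark}

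The choice of the flow \eqref{flow} goes back to the following observation. Under parallel displacement, each angle $\arctan\lambda_i$ decreases at unit speed. Smoczyk \cite{Smoczyk} took the Lagrangian angle $\sum_i\arctan\lambda_i$ as the speed of a flow, as Andrews \cite{Andrews} had done in $S^3$. He showed that it solves a linear equation with a negative constant as zero order coefficient. For $n=2$ he used the resulting exponential decay to control $K$ and to obtain convergence to a maximal surface.

Our speed also decays exponentially, and we use this twice. The bound on $\phi$ pinches $\lambda_1\lambda_n$, which replaces the barriers. The integrability of $\phi$ in time turns a local curvature estimate into a uniform one. The limits are related as well. The hypersurface at distance $\pi/4$ in the future of the leaf $F_0=1$ has principal curvatures $|\kappa_i|<1$ with $\sum_i\kappa_i/(1-\kappa_i^2)=0$, and for $n=2$ it is the maximal surface.

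In dimension $2+1$ the result of \cite{BBZ} was extended to surfaces without a group action by Bonsante and Seppi \cite{BS}, and it remains a basic tool, see for example \cite{PSS}. The closest precedent of Theorem \ref{main2} is due to Bonsante and Fillastre \cite{BF}. They showed that a flat spacetime of higher dimension need not contain a smooth hypersurface with $K=1$. There, as here, the obstruction is Pogorelov's singular solution of the Monge--Amp\`ere equation \cite{Pogorelov}. Our examples are bending deformations \cite{JM} of doubles, and the singularity forms on the side of the convex core opposite to the bending. For hyperbolic ends, Smith \cite{Smith} replaced $K$ by the special Lagrangian curvature. That function has $\rho_+=1$ for $n\ge3$, so it cannot be used in our setting.

The paper proceeds as follows. Section \ref{sec 2} collects the geometry of convex hypersurfaces. In section \ref{sec 3} we compute their variations and choose the speed. Section \ref{sec 4} contains the a priori estimates and the proof of Theorem \ref{main1}. Theorem \ref{main2} and Corollary \ref{cor} are proved in section \ref{sec 5}, and $M_0$ is constructed in the appendix.

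\section{Geometry of convex hypersurfaces in anti-de Sitter spacetimes}\label{sec 2}

Let $\R^{n,2}$ carry the standard form $\ip\cdot\cdot$ of signature $(n,2)$ and the standard Euclidean norm $\|\cdot\|$. Anti-de Sitter space is the quadric $\ads=\{\ip XX=-1\}$, on which $\|X\|\ge1$. A region of $\ads$ is called convex if the cone over it is convex.

Let $\Lambda$ be a set of null rays that is homeomorphic to $S^{n-1}$ and \emph{acausal}, meaning that $\ip\xi{\xi'}<0$ for distinct rays of $\Lambda$. Put
$$\Omega=\{X\in\ads:\ip X\xi<0\ \text{ for all }\xi\in\Lambda\}\,,$$
and let $\CC$ be the intersection of $\ads$ with the convex cone generated by $\Lambda$. Then $\CC$ is closed in $\ads$, $\CC\subset\Omega$, and $\ip YX<0$ for $Y\in\CC$, $X\in\Omega$. A GHMC spacetime is \emph{quasi-Fuchsian} if it has the form $M=\Omega/\Gamma$, where $\Gamma\subset SO_0(n,2)$ is discrete, torsion free and preserves $\Lambda$. We use the following standard facts, see \cite{Mess,ABBZ,BM,DGK}.
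\begin{enumerate}[(A)]
\item $\Gamma$ acts freely and properly on $\Omega$, and the convex core $\CC/\Gamma$ is compact. The set $\Omega\setminus\CC$ is the disjoint union of two open sets $\Omega^\pm$. Every inextendible future directed causal curve in $\Omega$ passes through $\Omega^-$, $\CC$ and $\Omega^+$ in this order. By definition $M^-=\Omega^-/\Gamma$.
\item A closed connected embedded spacelike hypersurface $\Sigma\subset M$ is a Cauchy hypersurface. Its preimage $\tilde\Sigma\subset\Omega$ is connected and closed in $\ads$, and its boundary at infinity is $\Lambda$. Every spacelike immersion $\Sigma\to M$ homotopic to the inclusion is an embedding.
\end{enumerate}
All Cauchy hypersurfaces below are smooth and spacelike. We write $I^\pm$ and $J^\pm$ for chronological and causal futures and pasts.

We regard the position $X$ and the normal $N$ of $\tilde\Sigma$ as maps into $\R^{n,2}$. With the fundamental forms $g_{ij}=\ip{X_i}{X_j}$ and $h_{ij}=\ip{N_i}{X_j}$ we have
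\begin{equation}\label{gauss}
\nabla_i\nabla_jX=g_{ij}X+h_{ij}N\,,\qquad\nabla_iN=h_i^kX_k\,.
\end{equation}
The tensor $\nabla h$ is totally symmetric. In a principal orthonormal frame the Gau\ss\ equation gives
\begin{equation}\label{simons}
\nabla_n\nabla_nh_{ii}=\nabla_i\nabla_ih_{nn}+(1+\lambda_i\lambda_n)(\lambda_n-\lambda_i)\,.
\end{equation}

\begin{lemma}\label{cone}
\begin{enumerate}[i)]
\item A vector $Z\ne0$ with $\ip Z\xi\le0$ for all $\xi\in\Lambda$ is timelike or spans a ray of $\Lambda$. In particular $\Omega$ is convex.
\item Every complete timelike geodesic of $\ads$ meets $\CC$.
\item If $E\subset\Omega$ is compact, the set of $Z\in\Omega$ with $\ip Za\ge0$ for some $a\in E$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be a negative definite plane and split $\R^{n,2}=\Pi^\perp\oplus\Pi$. Each null ray is spanned by a vector $(e,y)$ with $|e|=|y|=1$. By acausality the map $(e,y)\mapsto e$ is injective on $\Lambda$, hence a homeomorphism onto $S^{n-1}$. Let $e\mapsto\xi_e$ be its inverse.

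If $Z=(x,y)\ne0$ has $|x|\ge|y|$ and $e=x/|x|$, then $\ip Z{\xi_e}\ge0$, with equality only if $Z$ is a positive multiple of $\xi_e$. This proves i). The timelike vector $\xi_e+\xi_{-e}$ lies in $\Pi$, which proves ii). By i), an unbounded sequence in $\Omega$ has a limit direction in $\Lambda$, and iii) follows.
\end{proof}

\begin{lemma}\label{dual}
Let $\Sigma$ be a convex hypersurface and let $D$ be the causal future of $\tilde\Sigma$ in $\Omega$. Then $D$ is convex, $\CC\subset D$, $\Sigma\subset M^-$, and for all $p\in\tilde\Sigma$
$$N(p)\in\Omega\,,\qquad\ip{N(p)}{Z}\le0\quad\text{for all }Z\in D\,.$$
The map $N$ parametrizes a Cauchy hypersurface $\Sigma^*$. For the opposite time orientation, $\Sigma^*$ is convex, with normal $X$ and principal curvatures $1/\lambda_i$.
\end{lemma}
\begin{proof}
The set $D$ is connected, locally convex and relatively closed in the convex open set $\Omega$. It is therefore convex, and $N(p)^\perp$ supports it. Since $D$ accumulates on all of $\Lambda$, we get $\CC\subset D$ and $\ip{N(p)}\xi\le0$ for $\xi\in\Lambda$. In case of equality, the ray from $X(p)$ to $\xi$ would lie in $D\cap N(p)^\perp$, contrary to $h>0$. Thus $N(p)\in\Omega$. Now $\ip XN=0$ shows $X(p)\notin\CC$, so $\Sigma\subset M^-$.

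By \eqref{gauss}, $N$ is an equivariant spacelike immersion with fundamental forms $h_i^kh_{kj}$ and $h_{ij}$ with respect to its past directed normal $X$. The last claim follows from (B).
\end{proof}

We call $\Sigma^*$ the \emph{dual} of $\Sigma$. The next lemma is the comparison principle, expressed in angles.

\begin{lemma}\label{compare}
Let $\Sigma,\Sigma'$ be Cauchy hypersurfaces such that $\Sigma'$ meets $J^+(\Sigma)$. Let $d\ge0$ be the maximal length of a future directed causal curve from $\Sigma$ to $\Sigma'$. Then there are $p\in\Sigma$ and $p'\in\Sigma'$ with
$$\arctan\lambda_i'(p')\le\arctan\lambda_i(p)-d\,,\qquad i=1,\dots,n\,.$$
If $\Sigma$ is replaced by a point of $I^-(\Sigma')$, then $d<\pi$ and $\lambda_n'(p')\le\cot d$ for some $p'\in\Sigma'$.
\end{lemma}
\begin{proof}
If $d=0$, then $\Sigma'$ touches $\Sigma$ from the past and the claim is clear. Otherwise we lift a maximizing geodesic to $\Omega$. It is orthogonal to both hypersurfaces, and $d<\pi$ because $\Omega$ contains no antipodal points. Its ends $X$ and $X'=\cos d\,X+\sin d\,N$ have the same tangent space. The function $-\ip X{X'}$ on $\tilde\Sigma\times\tilde\Sigma'$ has a local minimum there, so by \eqref{gauss}
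$$(\cos d\,g+\sin d\,h)(V,V)+(\cos d\,g-\sin d\,h')(V',V')\ge2\ip V{V'}$$
for all tangent vectors $V,V'$. Hence $\cos d+\sin d\,h$ is positive definite and
$$h'\le(\cos d\,h-\sin d)(\cos d+\sin d\,h)^{-1}.$$
The right hand side has the eigenvalues $\tan(\arctan\lambda_i-d)$, and the positivity gives $|\arctan\lambda_i-d|<\pi/2$. If $\Sigma$ is a point, take $V=0$.
\end{proof}

\begin{lemma}\label{start}
Every point $o\in M^-$ lies in the chronological past of some convex hypersurface.
\end{lemma}
\begin{proof}
Choose an invariant open neighborhood $O$ of $\CC$ such that $O/\Gamma$ is relatively compact and misses $J^-(o)$. For each $Z\in\Omega\setminus\CC$, convex separation gives $a\in\Omega$ with $\ip Za>0$. So there is a finite union $\mathcal O\subset\Omega$ of orbits such that each $Z\in\partial O\cap\Omega^-$ has $\ip Za>0$ for some $a\in\mathcal O$. Let $\vartheta$ be smooth and convex, zero on $(-\infty,0]$ and positive elsewhere, and put
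$$f(X)=\sum_{a\in\mathcal O}\vartheta(\ip Xa)\,,\qquad X\in\Omega\,.$$
Bounded subsets of an orbit $\Gamma a$ are finite. Indeed $|\ip aY|\ge c\|Y\|$ on $\CC$, so for fixed $Y\in\CC$ and $\gamma\in\Gamma$ a bound on $\gamma a$ confines $\gamma^{-1}Y$ to a compact subset of $\CC$. By Lemma \ref{cone} iii) the sum is locally finite.

Let $X\in\Omega^-$ and $\ip Xa>0$. Since $X+a$ is timelike, $\ip Xa<1$. Thus $a=\cos d\,X+\sin d\,T$, where $\pi/2<d<\pi$ and $T$ is a unit timelike tangent vector at $X$. The geodesic $\cos s\,X+\sin s\,T$ meets $\CC$ in a point having negative product with both $X$ and $a$. This point has $0<s<\pi/2$, so $T$ is future directed. The gradient of $\ip\cdot a$ at $X$ is $\sin d\,T$.

On $\Omega^-\cap\{f>0\}$ the gradient of $f$ is therefore future timelike. The Hessian of $\ip\cdot a$ on $\ads$ is $\ip\cdot a$ times the metric, so there the Hessian of $f$ is positive on spacelike vectors. Consequently the positive level sets of $f$ in $\Omega^-$ are spacelike with $h>0$. Now $f=0$ on $\CC$, and $f$ has a positive lower bound on $\partial O\cap\Omega^-$. For small $\varepsilon>0$ the set $\{f=\varepsilon\}\cap O\cap\Omega^-$ is thus nonempty with compact quotient. By (B), a component of this quotient is a convex hypersurface, and it misses $J^-(o)$.
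\end{proof}

\section{Variations of convex hypersurfaces in anti-de Sitter spacetimes}\label{sec 3}

Under a normal variation $\frac d{dt}X=fN$ one has (cf.\ \cite{Gerhardt,Smoczyk})
\begin{equation}\label{var}
\begin{gathered}
\frac d{dt}g_{ij}=2fh_{ij}\,,\qquad\frac d{dt}N=\nabla f-fX\,,\\
\frac d{dt}h^i_j=\nabla^i\nabla_jf-f(\delta^i_j+h^i_kh^k_j)\,.
\end{gathered}
\end{equation}
For a symmetric function $\Phi$ of the principal curvatures we put
$$\Phi^{ij}=\frac{\partial\Phi}{\partial h_{ij}}\,,\qquad\Phi^i=\frac{\partial\Phi}{\partial\lambda_i}\,,\qquad T_m=\sum_i\Phi^i\lambda_i^m\,.$$
Then \eqref{var} gives
\begin{equation}\label{lin}
\frac d{dt}\Phi=\Phi^{ij}\nabla_i\nabla_jf-(T_0+T_2)f\,.
\end{equation}

We want hypersurfaces of constant $F$ to be stationary, so we try $\Phi=\chi(F)$. At an umbilic point $T_0+T_2=\chi'(F)(1+F^2)$. As in \cite{Smoczyk} we ask this coefficient to be $1$, and so from now on
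$$\Phi=\arctan F\,,\qquad f=\phi=\Phi-\alpha\,,\qquad\LL=\frac d{dt}-\Phi^{ij}\nabla_i\nabla_j\,.$$
In this section and the next, $F$ is concave and balanced. Then $\Phi$ is concave as well, and $\Phi^1\ge\dots\ge\Phi^n>0$. The coefficient $T_0+T_2$ has a uniform lower bound at all points:

\begin{lemma}\label{struct}
With $b=1/(4B^4)$ we have
$$T_1=\frac F{1+F^2}\le\frac12\,,\qquad T_2\ge b\,T_1\lambda_n\,,\qquad T_0+T_2\ge b\,.$$
\end{lemma}
\begin{proof}
The first relation is Euler's identity. By \eqref{bal}, replacing $\lambda_n$ by $4B^4\lambda_n$ at least doubles $F$. Concavity then gives $4B^4\lambda_nF^n\ge F$, which implies the second relation. Concavity also gives
$$1=F(1,\dots,1)\le F+\sum_iF^i(1-\lambda_i)=\sum_iF^i\,.$$
Since $\lambda_n\ge F$, we obtain $(1+F^2)(T_0+T_2)\ge1+bF^2$.
\end{proof}

The flow \eqref{flow} is parabolic. It has a solution on a maximal interval $[0,T)$, consisting of convex hypersurfaces $\Sigma^t$. For $A\ge1$ let $\KK_A$ be the set of convex hypersurfaces of $M$ with
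$$A^{-1}\le\lambda_1\lambda_n\le A\,.$$

\begin{lemma}\label{decay}
Along the flow $|\phi|\le\frac\pi2e^{-bt}$, and $F$ stays in a compact subset of $(0,\infty)$. There are constants $A$ and $c_0>0$ such that $\Sigma^t\in\KK_A$ and $T_2\ge c_0\lambda_n$ for all $t\in[0,T)$.
\end{lemma}
\begin{proof}
By \eqref{lin} we have $\LL\phi=-(T_0+T_2)\phi$. Lemma \ref{struct} and the maximum principle give
$$\min\{0,\min\phi(\cdot,0)\}\le e^{bt}\phi\le\max\{0,\max\phi(\cdot,0)\}\,.$$
So $\arctan F=\alpha+\phi$ stays in a compact subset of $(0,\pi/2)$. The rest follows from \eqref{bal} and Lemma \ref{struct}.
\end{proof}

For $a\in\Omega$ we define two functions on $\tilde\Sigma$ by
\begin{equation}\label{etanu}
\eta=\ip Xa\,,\qquad\nu=-\ip Na\,.
\end{equation}
Then $a=\nabla\eta-\eta X+\nu N$ and $|\nabla\eta|^2=\eta^2+\nu^2-1$.

\begin{lemma}\label{evol}
Along the flow
$$\LL\eta=-T_0\eta-(\phi-T_1)\nu\,,\qquad\LL\nu=-T_2\nu+(\phi+T_1)\eta\,,$$
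and in a principal orthonormal frame
$$\LL h^n_n\le-\frac2{\lambda_n}\sum_i(\Phi^i-\Phi^n)(\nabla_ih_{nn})^2+(T_0-T_2)\lambda_n+3(1+\lambda_n^2)\,.$$
\end{lemma}
\begin{proof}
From \eqref{gauss}, \eqref{var} and the Codazzi equation we get
$$\LL X=-T_0X+(\phi-T_1)N\,,\qquad\LL N=-T_2N-(\phi+T_1)X\,.$$
This gives the first two equations. By \eqref{simons} and \eqref{var},
$$\LL h^n_n=\Phi^{ij,kl}\nabla_nh_{ij}\nabla_nh_{kl}+(T_0-T_2)\lambda_n+T_1(\lambda_n^2-1)-\phi(1+\lambda_n^2)\,.$$
For a symmetric matrix $S$, the second derivative of $\Phi$ is
$$\Phi^{ij,kl}S_{ij}S_{kl}=\sum_{i,j}\frac{\partial^2\Phi}{\partial\lambda_i\partial\lambda_j}S_{ii}S_{jj}+\sum_{i\ne j}\frac{\Phi^i-\Phi^j}{\lambda_i-\lambda_j}S_{ij}^2\,,$$
the quotients being read as limits where $\lambda_i=\lambda_j$. The first sum and each term of the second are nonpositive. We keep only the terms with $i=n$ or $j=n$ in the second sum, and use $\lambda_n-\lambda_i\le\lambda_n$ and $\nabla_nh_{in}=\nabla_ih_{nn}$. Finally $T_1+|\phi|\le3$.
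\end{proof}

\section{The balanced case}\label{sec 4}

Condition \eqref{bal} enters the geometry through the following lemma. For $n=2$ it is Alexandrov's theorem on the strict convexity of functions with $\det D^2u\ge c$ \cite{Alexandrov}.

\begin{lemma}\label{alex}
Let $u_j$ be smooth convex functions on a ball of $\R^n$, converging locally uniformly to $u$. Suppose that the product of the smallest and the largest eigenvalue of $D^2u_j$ is at least $c>0$. Then $u$ is not affine on any segment.
\end{lemma}
\begin{proof}
Otherwise, after a rigid motion and the subtraction of an affine function, $u(s,0)=0$ for $|s|<\delta$, where $(s,y)\in\R\times\R^{n-1}$. The subdifferential of $u$ is the same at all points of this open segment. Hence, as $r\downarrow0$, the locally uniformly bounded functions $u(s,ry)/r$ converge to a function $w(y)$ that does not depend on $s$.

Put $v(s,y)=u_j(s,ry)/r$. Then
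$$v_{ss}\,(r^2v_{ss}+\Delta_yv)=\bigl(\partial_s^2u_j\,\Delta u_j\bigr)(s,ry)\ge c\,.$$
Let $\chi\ge0$ be smooth with compact support in $\{|s|<\delta,\ |y|<1\}$ and $\int\chi=1$. The Cauchy--Schwarz inequality and integration by parts give
$$c\le\int v\,\chi_{ss}\cdot\int v\,(r^2\chi_{ss}+\Delta_y\chi)\,.$$
Let $j\to\infty$ and then $r\to0$. The first factor tends to $\int w(y)\chi_{ss}=0$ and the second stays bounded. This is a contradiction.
\end{proof}

\subsection{$C^0$- and $C^1$-estimates}

Let $Y\in\Omega$ and let $v$ be a future unit timelike vector at $Y$. The \emph{chart at $(Y,v)$} assigns to $(x,z)$, with $x\perp Y,v$, the point of $\ads$ on the ray through $Y+x+zv$. Near the origin, vertical lines are timelike. So there is a fixed ball over which every convex hypersurface passing close enough to $Y$ is the graph of a bounded function $u$. Locally $D$ is the epigraph, so $u$ is convex. Writing $X=\varrho\,(Y+x+uv)$ with $\varrho>0$, we have
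\begin{equation}\label{chart}
h_{ik}=-\varrho\ip vN\,u_{ik}\,.
\end{equation}
Since $N\in\Omega$ and $\ip NX=0$, Lemma \ref{cone} iii) bounds $\|N\|$ on these graphs uniformly. Thus $g$ is uniformly equivalent to the Euclidean metric, and the $\lambda_i$ are uniformly comparable to the eigenvalues of $D^2u$.

\begin{lemma}\label{noseg}
Let $\Sigma_j\in\KK_A$ and $p_j\in\tilde\Sigma_j$ with $X(p_j)\to Y\in\Omega$ and $N(p_j)\to v$. Let $Z_j$ lie in the causal future $D_j$ of $\tilde\Sigma_j$, and suppose that $Z_j/\|Z_j\|\to Z$ with $\ip Zv\ge0$. Then $Z$ is a positive multiple of $Y$. Moreover $Y\notin\CC$.
\end{lemma}
\begin{proof}
Lemma \ref{dual} gives $\ip Zv=0$. In the chart at $(Y,v)$, a subsequence of the graph functions converges to a convex function $u\ge0$ with $u(0)=0$, and Lemma \ref{alex} applies to it. By the convexity of $D_j$, the rays through $Y+sZ$ belong to the epigraph of $u$ for small $s\ge0$, and they have height $z=0$. If $Z$ were not a multiple of $Y$, then $u$ would vanish on a segment. The multiple is positive, because $\ip Z\xi\le0$ on $\Lambda$.

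If $Y\in\CC$, then $Y$ is a positive combination of vectors $\xi\in\Lambda$. Each has $\ip\xi v\le0$, and $\ip Yv=0$ forces equality. Such a $\xi$ is a limit direction of $\CC\subset D_j$ and is not a multiple of $Y$. This contradicts the first claim.
\end{proof}

The duals of the members of $\KK_A$ satisfy the same pinching. So Lemma \ref{noseg} also applies to them, with the opposite time orientation.

\begin{lemma}\label{c1}
There is an invariant set $E\subset\Omega$, closed in $\ads$, which contains $\tilde\Sigma$ for all $\Sigma\in\KK_A$. Modulo $\Gamma$, the pairs $(X(p),N(p))$ with $p\in\tilde\Sigma$, $\Sigma\in\KK_A$ lie in a compact subset of $\Omega\times\Omega$.
\end{lemma}
\begin{proof}
By Lemma \ref{noseg}, the local bound on $N$ and the compactness of $\CC/\Gamma$, some invariant connected neighborhood $U$ of $\CC$ is missed by all $\tilde\Sigma$ with $\Sigma\in\KK_A$, and by their duals. Put
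$$E=\{Z\in\ads:\ip ZY\le0\ \text{ for all }Y\in U\}\,.$$
Lemma \ref{dual}, applied to $\Sigma$ and $\Sigma^*$, shows $N(p),X(p)\in E$.

Choose a compact set $\CC_0$ with $\Gamma\CC_0=\CC$. For some $\varepsilon>0$, the cone over $U$ contains the Euclidean $\varepsilon$-neighborhood of $\CC_0$. Hence
\begin{equation}\label{margin}
\ip ZY\le-\varepsilon\|Z\|\qquad\text{for }Z\in E\,,\ Y\in\CC_0\,.
\end{equation}
By invariance, $\ip ZY\le-\varepsilon$ on $E\times\CC$. For $Y\in\CC$ and $\xi\in\Lambda$ the ray $e^{-s}Y+\sinh s\,\xi/|\ip Y\xi|$, $s\ge0$, lies in $\CC$. Letting $s\to\infty$ we see that $\ip Z\xi<0$. Thus $E\subset\Omega$.

The geodesic in the plane of $X(p)$ and $N(p)$ meets $\CC$ in a point $Y$, which we may move into $\CC_0$. Both $|\ip{X(p)}Y|$ and $|\ip{N(p)}Y|$ are at most $1$. By \eqref{margin}, $\|X(p)\|$ and $\|N(p)\|$ are at most $1/\varepsilon$.
\end{proof}

We also need to know that the normal is almost constant on thin caps.

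\begin{lemma}\label{cap}
For each $\varepsilon>0$ there is $0<\delta(\varepsilon)<\varepsilon$ with the following property. Let $\Sigma\in\KK_A$ and $a\in\Omega$, and suppose that the function $\eta$ in \eqref{etanu} has a critical point $p$ with $0\le\eta(p)\le\delta(\varepsilon)$. Then $\eta\le\varepsilon$ and $|\nu-1|\le\varepsilon$ on the cap $\{\eta\ge0\}\subset\tilde\Sigma$.
\end{lemma}
\begin{proof}
Take sequences $\Sigma_j$, $a_j$, $p_j$ as in the statement with $\eta(p_j)\to0$, and points $q_j$ in the caps. By Lemma \ref{c1} we may assume $(X(p_j),N(p_j))\to(Y,v)\in\Omega\times\Omega$. At $p_j$ we have $a_j=-\eta X+\nu N$ and $\eta^2+\nu^2=1$. Here $\nu>0$, since $a_j$, $X$ and $N$ all lie in $\Omega$. Hence $a_j\to v$.

Every limit direction $Z$ of $X(q_j)$ has $\ip Zv\ge0$. So $X(q_j)\to Y$ by Lemma \ref{noseg}. Every limit direction of $N(q_j)$ is then orthogonal to $Y$, and Lemma \ref{noseg} for the duals gives $N(q_j)\to v$. Therefore $\eta(q_j)\to0$ and $\nu(q_j)\to1$.
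\end{proof}

\subsection{$C^2$-estimates}

The bad reaction term in the equation for $\log\lambda_n$ is of order $\lambda_n$, and so is the good term $T_2$. On a thin cap we can give $T_2$ a large weight. The test function is of Pogorelov type, and the splitting of the indices is taken from \cite{SUW}.

\begin{lemma}\label{c2}
Along the flow the principal curvatures stay in a compact subset of $(0,\infty)$.
\end{lemma}
\begin{proof}
By Lemma \ref{decay} it suffices to bound $\lambda_n$. Fix $\varepsilon=\min\{1/2,c_0/84\}$ and let $\delta=\delta(\varepsilon)$. By Lemma \ref{c1} we can choose $0<\delta'\le\delta(\delta/2)$ so small that
\begin{equation}\label{defa}
a=-\delta'X(p,t_0)+\sqrt{1-\delta'^2}\,N(p,t_0)\in\Omega
\end{equation}
for all $p$ and $t_0$. Let $[t_0,t_1]\subset[0,T)$ be an interval with
\begin{equation}\label{short}
\int_{t_0}^{t_1}\max|\phi|\,dt\le\frac{\delta'}4\,.
\end{equation}
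We claim that, with $C$ independent of the interval,
\begin{equation}\label{step}
\lambda_n(p,t)\le C\bigl(1+\max\lambda_n(\cdot,t_0)\bigr)\qquad\text{for }t\in[t_0,t_1]\,.
\end{equation}
By Lemma \ref{decay}, $\int_0^T\max|\phi|\,dt\le\pi/(2b)$. So every interval $[0,t]$ splits into at most $1+2\pi/(b\delta')$ intervals satisfying \eqref{short}, and the lemma follows from the claim.

Fix $p$ and define $\eta,\nu$ with the vector \eqref{defa}. By Lemmas \ref{cone} iii) and \ref{c1} the caps lie in a compact subset of $\Omega$. Hence $\{\eta\ge0\}\subset\tilde\Sigma\times[t_0,t_1]$ is compact. At time $t_0$ the point $p$ is critical for $\eta$ with value $\delta'$, so $\max\eta\le\delta/2$ by Lemma \ref{cap}. As long as $0\le\max\eta\le\delta$, that lemma applies at the maximum point and gives $|\frac d{dt}\eta|=|\phi|\nu\le2|\phi|$ on the cap. In view of \eqref{short}, the following therefore hold on all of $[t_0,t_1]$:
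$$\eta(p,t)\ge\delta'/2\,,\qquad\eta<\delta<\varepsilon\,,\qquad|\nu-1|\le\varepsilon\ \text{ on the cap}\,.$$

On $\{\eta>0\}$ consider
$$w=\log\lambda_n+4\log\eta+\psi(\nu)\,,\qquad\psi(\nu)=-\tfrac12\log(1+2\varepsilon-\nu)\,.$$
Then $\psi$ is bounded, $\psi''=2\psi'^2$ and $\frac1{6\varepsilon}\le\psi'\le\frac1{2\varepsilon}$. For \eqref{step} it is enough to bound $\eta\lambda_n$ at a maximum point of $w$ with $t>t_0$ and $\lambda_n\ge1$.

Choose a principal frame at such a point. As usual we replace $\lambda_n$ by the smooth lower bound $h(e,e)/g(e,e)$, where $e$ extends $e_n$ by radial parallel transport and is independent of $t$. With $l_i=\nabla_ih_{nn}/\lambda_n$ we get
\begin{equation}\label{crit}
l_i+4\frac{\eta_i}\eta+\psi'\nu_i=0\,.
\end{equation}
Lemma \ref{evol} gives
\begin{equation}\label{maxw}
0\le\LL w\le\sum_iG_i-3T_0-(1+\psi'\nu)T_2+6\lambda_n+\frac C\eta\,,
\end{equation}
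where
$$G_i=(2\Phi^n-\Phi^i)\,l_i^2+4\Phi^i\frac{\eta_i^2}{\eta^2}-2\Phi^i\psi'^2\nu_i^2\,.$$

Suppose first that $\Phi^i\ge4\Phi^n$. Then $2\Phi^n-\Phi^i\le-\Phi^i/2$, and \eqref{crit} gives $4\eta_i^2/\eta^2\le\frac12l_i^2+\frac12\psi'^2\nu_i^2$. Hence $G_i\le0$.

Otherwise $\Phi^i<4\Phi^n\le4T_1/\lambda_n\le2/\lambda_n$. We use $2\Phi^n-\Phi^i\le\Phi^i$ and $l_i^2\le32\eta_i^2/\eta^2+2\psi'^2\nu_i^2$ to obtain $G_i\le72\,\eta_i^2/(\lambda_n\eta^2)$.

Finally $|\nabla\eta|^2\le2$ and $\psi'\nu T_2\ge c_0\lambda_n/(12\varepsilon)\ge7\lambda_n$. So \eqref{maxw} becomes
$$\lambda_n\le\frac C\eta+\frac{144}{\lambda_n\eta^2}\,,$$
which bounds $\eta\lambda_n$.
\end{proof}

\subsection{Longtime existence and convergence}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
By Lemmas \ref{c1} and \ref{c2} the hypersurfaces $\Sigma^t$ stay in a compact subset of $M$ and are locally uniformly spacelike graphs with bounded $C^2$-norm. The equation for the graph functions is uniformly parabolic and concave in the second derivatives. Krylov's $C^{2,\theta}$-estimate \cite{Krylov} and Schauder theory bound all higher derivatives. By \eqref{var} and Lemma \ref{decay}, the metrics $g(t)$ are uniformly equivalent. Hence $T=\infty$. Interpolation with $|\phi|\le\frac\pi2e^{-bt}$ shows that all derivatives of $\phi$ decay exponentially. The flow therefore converges smoothly and exponentially to a convex hypersurface $\Sigma_\alpha$ with $F=\tan\alpha$. Initial data exist by Lemma \ref{start}.

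Let $\Sigma,\Sigma'$ be convex hypersurfaces. Lemma \ref{compare} shows:
\begin{equation}\label{order}
\text{if }\Sigma'\text{ meets }J^+(\Sigma)\,,\text{ then }\min_{\Sigma'}F\le\max_\Sigma F\,,
\end{equation}
and the inequality is strict if $\Sigma'$ meets $I^+(\Sigma)$. Thus $\Sigma_\alpha$ is unique, and $\Sigma_{\alpha'}\subset I^-(\Sigma_\alpha)$ for $\alpha'>\alpha$.

The operator on the right of \eqref{lin} is invertible, since $T_0+T_2>0$. By the implicit function theorem and uniqueness, $\Sigma_\alpha$ depends smoothly on $\alpha$. Its normal velocity $f$ solves $\Phi^{ij}\nabla_i\nabla_jf-(T_0+T_2)f=1$, so $f<0$. Hence the $\Sigma_\alpha$ smoothly foliate an open subset of $M^-$, on which $-\alpha$ is a time function.

Let $o\in M^-$. By Lemma \ref{start} and \eqref{order}, $o\in I^-(\Sigma_\alpha)$ for small $\alpha$. Now fix a point $o'$ joined to $o$ by a future directed timelike segment of length $d_0>0$. If $o\in J^-(\Sigma_\alpha)$, then Lemma \ref{compare} for $o'$ gives $\tan\alpha\le\min\lambda_n\le\cot d_0$. So $o\in I^+(\Sigma_\alpha)$ for $\alpha$ close to $\pi/2$. Both conditions are open in $\alpha$, and therefore $o$ lies on some $\Sigma_\alpha$.
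\end{proof}

\section{The unbalanced case}\label{sec 5}

We need a convex core whose past boundary has both a conical edge and a flat face. The following lemma is proved in the appendix.

\begin{lemma}\label{example}
For each $n\ge2$ there are quasi-Fuchsian spacetimes $M_0=\Omega/\Gamma$, with holonomy arbitrarily close to a Fuchsian one, with the following properties.
\begin{enumerate}[a)]
\item There is an orthogonal splitting $\R^{n,2}=V\oplus\R^{n-1}\oplus\R v$, where $V$ is spanned by two vectors $\xi_\pm\in\Lambda$ and the unit timelike vector $v$ is future directed along $\CC\cap V$. Some $\gamma\in\Gamma$ acts by $\xi_\pm\mapsto L^{\pm1}\xi_\pm$, $L>1$, and trivially on $V^\perp$. If vectors are written as $y_+\xi_++y_-\xi_-+x+zv$, then $z\ge m|x|$ on $\Lambda$ for some $m>0$.
\item There is a unit timelike vector $v_*$ with $\ip{v_*}\xi\le0$ on $\Lambda$ such that $\CC\cap v_*^\perp$ has an interior point $Y_*$ relative to $\ads\cap\,v_*^\perp$. At $Y_*$ the vector $v_*$ is future directed.
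\end{enumerate}
\end{lemma}

Along the edge we use a barrier modeled on Pogorelov's example.

\begin{lemma}\label{edge}
Let $1<\beta<2$. There are $c,R>0$ such that every convex hypersurface of $M_0$ has a point at which
$$\lambda_1\ge c\,r^\beta\,,\qquad\lambda_2\ge c\,r^{\beta-2}\qquad\text{for some }0<r\le R\,.$$
\end{lemma}
\begin{proof}
Let $\mathcal R=\{X\in\Omega:z\le\frac m2|x|\}$. On $\Omega$ we have $y_\pm>0$, and by a power of $\gamma$ we can achieve $1\le y_+/y_-\le L^2$. This part of $\mathcal R$ is bounded. Otherwise it would have a limit direction in $\Lambda$ with $m|x|\le z\le\frac m2|x|$. That would be a null vector of $V$ with comparable $y_+$ and $y_-$, which is impossible. Hence $|x|\le R$ on $\mathcal R$ for some $R$. By (B), $\tilde\Sigma\cap\mathcal R$ is compact modulo $\gamma$ for every convex hypersurface $\Sigma$.

Put $\varepsilon=\frac m2R^{1-\beta}$ and consider the $\gamma$-invariant function
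$$\omega=z-u(x)\,,\qquad u(x)=\varepsilon|x|^\beta\,.$$
At the points of $\mathcal R$ with $z=\frac m2|x|$ we have $\omega\ge0$. For $Y\in\CC\cap V$, the past directed geodesic $\cos s\,Y-\sin s\,v$ meets $\tilde\Sigma$ at some $0<s<\pi$, where $x=0$ and $\omega=z<0$. So $\omega$ attains a negative minimum on $\tilde\Sigma\cap\mathcal R$ at a point $p$, and $p$ is a local minimum on $\tilde\Sigma$.

Let $S\subset T_p\tilde\Sigma$ consist of the vectors whose $V$-component is a multiple of the timelike vector $\xi_++\xi_-$. Then $\dim S\ge n-1$, and $g\le|dx|^2$ on $S$. We have $r=|x(p)|>0$. Otherwise, along a curve in $\tilde\Sigma$ with nonzero initial velocity in $S$, we would get
$$\omega(s)+\omega(-s)-2\omega(0)\le Cs^2-c'|s|^\beta<0$$
for small $s\neq0$.

The gradient of $\omega$ in $\R^{n,2}$ has squared length $|Du|^2-1\ge-1$, and at $p$ it lies in the plane of $X$ and $N$. Hence $|d\omega(N)|\le1$. By \eqref{gauss}, at $p$
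$$0\le\nabla^2\omega=-D^2u(dx,dx)+(z-\beta u)\,g+d\omega(N)\,h\,.$$
Since $z<u$ and $h>0$, this gives
$$h\ge\varepsilon(\beta-1)\bigl(r^{\beta-2}|dx|^2+r^\beta g\bigr)\,.$$
The claim follows with $c=\varepsilon(\beta-1)$.
\end{proof}

Near the face, on the other hand, all curvatures become small. Put
$$Y(s)=\cos s\,Y_*-\sin s\,v_*\,.$$
For small $s>0$ this point lies in $\Omega^-$, because $\ip{Y(s)}{v_*}>0$.

\begin{lemma}\label{face}
If $\Sigma_j$ are convex hypersurfaces with $Y(s_j)\in\tilde\Sigma_j$ and $s_j\to0$, then $\min_{\Sigma_j}\lambda_n\to0$.
\end{lemma}
\begin{proof}
In the chart at $(Y_*,v_*)$, the set $\CC$ contains a ball of $\{z=0\}$ about the origin. On this ball the convex graph functions satisfy $u_j\le0$, and hence $u_j\ge2u_j(0)\to0$. For any $\varepsilon>0$ and large $j$, the function $u_j-\varepsilon|x|^2$ has an interior maximum. There $D^2u_j\le2\varepsilon$, and \eqref{chart} gives $\lambda_n\le C\varepsilon$.
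\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
i) Since $\rho_-<1/2$, we can choose $\beta\in(1,2)$ with $\beta\le2-2\rho_-$. At the point given by Lemma \ref{edge},
$$F\ge c\,r^{\beta-2}F(r^2,1,\dots,1)\ge c'r^{\beta-2+2\rho_-}\ge c'R^{\beta-2+2\rho_-}\,.$$
This is the lower bound for $\max F$. An $F$-time would have a leaf through $Y(s)$ for each small $s>0$. By Lemma \ref{face} the constant value of $F$ on that leaf tends to zero with $s$, a contradiction.

ii) Let $F^*(\lambda)=1/F(\lambda_1^{-1},\dots,\lambda_n^{-1})$. This is a curvature function of power type, with
$$F^*(s,1,\dots,1)=\frac s{F(s,\dots,s,1)}\asymp s^{1-\rho_+}\,.$$
So i) applies to $F^*$. The dual of a convex hypersurface $\Sigma$ of $M_1$ is a convex hypersurface $\Sigma^*$ of $M_0$, and $F^*=1/F$ at corresponding points. This gives the upper bound for $\min F$.

Suppose that $M_1^-$ has an $F$-time. For small $\varepsilon>0$ the point $a=\cos\varepsilon\,v_*+\sin\varepsilon\,Y_*$ belongs to $\Omega$. By (A) it lies in the future, with respect to $M_1$, of some leaf $\Sigma$. By Lemma \ref{dual}, $\ip a\cdot\le0$ on $\tilde\Sigma^*$. Now $\tilde\Sigma^*$ contains a point $Y(s)$ with $0<s<\pi$, and $\ip a{Y(s)}=\sin(s-\varepsilon)$. Thus $s\le\varepsilon$. By Lemma \ref{face} the constant value of $F^*$ on $\Sigma^*$ tends to zero with $\varepsilon$, contrary to i).
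\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
By Lemmas \ref{start} and \ref{compare}, every Cauchy hypersurface in the past of the convex core has a point where $h>0$. If $K$ is constant on it, then $K>0$ and the hypersurface is convex. So i) follows from the two parts of Theorem \ref{main2} with $F=K^{1/n}$. If $F$ is of power type and not balanced, then $\rho_-<1/2$ or $\rho_+>1/2$. Hence ii) follows from the two theorems.
\end{proof}

\section{Appendix}\label{sec 6}

We construct the spacetimes of Lemma \ref{example}. Let $e_0$ be a unit timelike vector and let $\mathbb H^n$ be the component of $\ads\cap\,e_0^\perp$ along which $e_0$ is future directed. In every dimension $n\ge2$ there is a compact connected orientable hyperbolic manifold $Q$ with nonempty totally geodesic boundary \cite{Millson}. Its universal cover is a convex set
$$P=\{p\in\mathbb H^n:\ip p{w_i}\le0\ \text{ for all }i\}\,,$$
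which is the convex hull of its ideal boundary $\partial_\infty P$. The $w_i\in e_0^\perp$ are the outer unit normals of a locally finite family of walls $H_i$, and $\ip{w_i}{w_j}<-1$ for $i\ne j$.

For $\mu\ge0$ put
$$\hat w_i=\cosh\mu\,w_i-\sinh\mu\,e_0\,,\qquad r_iZ=Z-2\ip Z{\hat w_i}\hat w_i\,.$$
The $\hat w_i$ are spacelike unit vectors with $\ip{\hat w_i}{\hat w_j}<-1$ for $i\ne j$. Let $W$ be the free product of groups of order two indexed by the walls. The reflections $r_i$ and the holonomy of $Q$ define a representation of $W\rtimes\pi_1Q$. The elements whose $W$-component has even length form the fundamental group of the double of $Q$, and we let $\Gamma$ be its image.

For $\mu=0$ this group is Fuchsian, and for $\mu>0$ it is the bending deformation of \cite{JM}. Every continuous deformation in $SO_0(n,2)$ of a cocompact Fuchsian representation is the holonomy of a quasi-Fuchsian spacetime \cite{Mess,Barbot}. Its limit set $\Lambda$ is the image of the Gromov boundary of $\Gamma$ under an equivariant homeomorphism, which sends attracting fixed points to attracting null directions \cite{BM}. In particular all orbits in $\Lambda$ are dense.

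Fix any $\mu>0$ and let $M_0=\Omega/\Gamma$. The attracting rays in $\Lambda$ of the elements of $\pi_1Q$ lie in the light cone of $e_0^\perp$. By acausality they all lie in the same half of it. Replacing $\Lambda$ by $-\Lambda$ if necessary, we have $\partial_\infty P\subset\Lambda$. Hence $P\subset\CC$, and $\Lambda$ is contained in the closure of $W\cdot\partial_\infty P$.

We find support planes of $\CC$ from the cut locus of $\partial P$, which also underlies Kojima's decomposition \cite{Kojima}. For $p$ in the interior of $P$ define $t\in(0,\pi/2)$ and $v(p)$ by
$$\tan t=\coth\mu\,\sinh\operatorname{dist}(p,\partial P)\,,\qquad v(p)=\cos t\,p+\sin t\,e_0\,.$$

\begin{lemma}\label{support}
We have $\ip{v(p)}{\hat w_i}\le0$, with equality exactly if $H_i$ is a nearest wall to $p$. Moreover $\ip{v(p)}\xi\le0$ for all $\xi\in\Lambda$, and $v(p)$ is future directed at each point of $\CC\cap v(p)^\perp$.
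\end{lemma}
\begin{proof}
The first claim follows from
$$\ip{v(p)}{\hat w_i}=\cos t\,\cosh\mu\,\bigl(\sinh\operatorname{dist}(p,\partial P)-\sinh\operatorname{dist}(p,H_i)\bigr)\,.$$

Let $Z_0\in\partial_\infty P$, so that $\ip{Z_0}{\hat w_j}\le0$ for all $j$. Let $Z_k=r_{i_k}Z_{k-1}$, where consecutive indices differ, and put $c_k=-\ip{Z_{k-1}}{\hat w_{i_k}}$. Then $Z_k=Z_{k-1}+2c_k\hat w_{i_k}$ and $\ip{Z_k}{\hat w_{i_k}}=c_k$. We claim that
$$c_k\ge0\,,\qquad\ip{Z_k}{\hat w_j}\le-c_k\quad\text{for }j\ne i_k\,.$$
The claim for $k-1$, or the choice of $Z_0$ if $k=1$, gives $c_k\ge0$ and $\ip{Z_{k-1}}{\hat w_j}\le c_k$ for all $j$. Therefore $\ip{Z_k}{\hat w_j}\le c_k-2c_k$ for $j\ne i_k$, which completes the induction. It follows that
$$\ip{v(p)}{Z_k}\le\ip{v(p)}{Z_0}=\cos t\,\ip p{Z_0}<0\,,$$
and the second claim follows by density.

The future directed geodesic $\cos s\,p+\sin s\,e_0$ has velocity $v(p)$ at the point $Y_0=\sin t\,p-\cos t\,e_0$. If $Y\in\CC\cap v(p)^\perp$, then $\sin t\,\ip Y{Y_0}=\ip Yp<0$. So $Y$ and $Y_0$ lie on the same sheet of $\ads\cap\,v(p)^\perp$, and $v(p)$ is future directed at $Y$ as well.
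\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{example}]
For $i\ne j$ the plane $V_{ij}$ spanned by $\hat w_i$ and $\hat w_j$ has signature $(1,1)$. The element $r_ir_j\in\Gamma$ acts on it by a nontrivial boost and fixes $V_{ij}^\perp$ pointwise. Hence $V_{ij}$ is spanned by two rays of $\Lambda$.

a) Since $Q$ is compact, there are two distinct walls $H_1,H_2$ at minimal distance. Let $p_0$ be the midpoint of their common perpendicular. Every other wall is strictly farther from $p_0$, for otherwise it would be closer to $H_1$ than $H_2$ is. Put $V=V_{12}$, $\gamma=r_1r_2$ and $v=v(p_0)$.

For the points $p$ near $p_0$ on the bisector of $H_1$ and $H_2$, both walls are nearest, so $v(p)\in V^\perp$. The map $p\mapsto v(p)$ is continuous and injective. By invariance of domain these vectors fill a neighborhood of $v$ in the $(n-1)$-dimensional hyperboloid $\ads\cap\,V^\perp$. By Lemma \ref{support} there is $m>0$ such that $\ip{v+x'}\xi\le0$ for all $\xi\in\Lambda$ and all $x'\in\R^{n-1}$ with $|x'|\le m$. This means $z\ge m|x|$ on $\Lambda$.

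b) Let $p_*$ maximize $\operatorname{dist}(\cdot,\partial P)$ on $P$, let $I$ index its nearest walls, and put $v_*=v(p_*)$. The vectors $w_i-w_j$, $i,j\in I$, lie in $T_{p_*}\mathbb H^n$, and we claim that they span it. Otherwise there is a geodesic $p(s)$ through $p_*$ along which the functions $-\ip{p(s)}{w_i}$, $i\in I$, coincide. For small $s$ their common value $f$ equals $\sinh\operatorname{dist}(p(s),\partial P)$. But $f''=f>0$, contrary to the choice of $p_*$.

Thus the $\hat w_i$, $i\in I$, span the $(n+1)$-dimensional space $v_*^\perp$. So do the planes $V_{ij}$ with $i,j\in I$, and hence the rays of $\Lambda\cap v_*^\perp$. The convex set $\CC\cap v_*^\perp$ therefore has a relative interior point $Y_*$.

In both parts the time orientations are given by Lemma \ref{support}. As $\mu\to0$ the holonomy tends to the Fuchsian one.
\end{proof}

\end{document}
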